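\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The orthogonality catastrophe at arbitrary strength]{On the exponent in the orthogonality catastrophe for impurities of arbitrary strength}
\author{Claude}
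\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the squared overlap $D$ of the ground states of $N$ free fermions with and without a bounded, compactly supported potential, in dimensions two and three. The potential need not be small, of one sign, or symmetric. Let $S$ be the scattering matrix and $\xi$ the spectral shift function at the Fermi energy, and put
$$
\gamma=\inf\Big\{\sum_j x_j^2:\ e^{-2\pi i x_j}\text{ are the eigenvalues of }S,\ \sum_j x_j=\xi\Big\}.
$$
We prove that $\log D/\log N\to-\gamma$ in probability for a generic potential in a Dirichlet box with random side ratios. For every potential and every container of inradius $L$ we prove $D\le L^{-\gamma+o(1)}$. The exponent $\gamma$ improves the known $\arcsin^2$ exponent, and for given $S$ it grows linearly in the displaced charge $|\xi|$.
\end{abstract}

\maketitle

\section{Introduction and results}

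Let $H$ be the Dirichlet Laplacian $-\Delta$ on a bounded open set $\Lambda\subset\R^d$, $d\in\{2,3\}$, and let $V$ be a bounded real potential supported in a fixed cube. Let $\varphi_j$ and $\psi_j$ be orthonormal eigenfunctions of $H$ and $H+V$, with eigenvalues $\lambda_1\le\lambda_2\le\dots$ and $\mu_1\le\mu_2\le\dots$. Fix a Fermi energy $E>0$ and set $N:=\#\{j:\lambda_j\le E\}$. If $P$ and $Q$ are the projections onto the first $N$ eigenfunctions of $H$ and $H+V$, the squared overlap of the two $N$-fermion ground states is
\begin{equation}
D_\Lambda(V):=\big|\det\big(\langle\varphi_j,\psi_k\rangle\big)_{j,k\le N}\big|^2=\det\big(I_N-P(1-Q)P\big).
\end{equation}

Anderson \cite{A1,A2} predicted that this determinant decays like a power of the size of the system. Write the eigenvalues of the scattering matrix $S(V)$ at energy $E$ as $e^{-2\pi i\theta_j}$. The exponent expected in physics is $\sum_j\theta_j^2$; see \cite{YY} for potentials without spherical symmetry. But the $\theta_j$ are only defined modulo $1$, and for a strong potential the formula means nothing until their branches are specified. Our aim is to find the right branches and to prove the power law. The exponent turns out to be
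\begin{equation}\label{gamma}
\gamma(V):=\inf\Big\{\sum_jx_j^2:\ x\in\ell^1,\ x_j\in\theta_j+\Z,\ \sum_jx_j=\xi(V)\Big\},
\end{equation}
where $\xi(V)$ is the spectral shift function at $E$. Thus Friedel's sum rule is the only constraint on the branches.

As an illustration, consider an impurity that binds $m$ particles but hardly scatters at the Fermi energy, so that $\xi\approx-m$ and $S-1$ is small in trace norm. Principal branches give an exponent close to $0$. Putting the whole phase into one channel gives $m^2$. Formula \eqref{gamma} gives $m$.

The strongest general result so far is due to Gebert, K\"uttler, M\"uller and Otte \cite{GKMO}, following \cite{GKM,KOS}. For $V\ge0$ and containers of size $L$ they proved $D_\Lambda(V)\le L^{-\gamma_0+o(1)}$, for almost every $E$ and along subsequences, with
\begin{equation}\label{gamma0}
\gamma_0=\frac1{\pi^2}\Tr\arcsin^2\Big|\frac{S-1}2\Big|=\sum_j\dist(\theta_j,\Z)^2 .
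\end{equation}
Their theorem allows any dimension and a background potential. They conjectured that $\gamma_0$ is the true exponent when the suitably defined phase shifts do not exceed $\pi/2$. Frank and Pushnitski \cite{FP} traced the appearance of $S$ to Hankel operators. Fedele and Gebert \cite{FG} found the same $\arcsin^2$ law for $\det(I_N-\beta H_N)$, where $H_N$ is a truncated Hankel contraction with jumps in its symbol and $|\beta|<1$. The overlap corresponds to $\beta=1$, where a single eigenvalue close to $1$ can change the exponent and traces of powers give no lower bound. Exact asymptotics are known for a point interaction in a ball \cite{G}, where $\gamma_0$ fails in the attractive case, and for a magnetic perturbation in one dimension \cite{KnOS}. We know of no published matching lower bound for bounded potentials in dimension $d\ge2$.

The proof has two parts. For the upper bound we insert a weight $|H-E|^\sigma$ and compare with a product of weighted Hankel operators. The parameter $\sigma$ acts as a Lagrange multiplier for the constraint in \eqref{gamma}. For the lower bound we never estimate small eigenvalues. We extend the upper bound to complex potentials, observe that it is attained at $V=0$, and spread the equality by the maximum principle. Level crossings are bypassed with the non-crossing rule of von Neumann and Wigner. Strongly repulsive and strongly attractive potentials need a further argument, based on Hopf's lemma and on the fact that corners always scatter.

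\subsection{Model and results}
Fix $E>0$ and an open cube $\Omega$ centred at $0$. Potentials are elements of $L^\infty(\Omega)$, extended by zero. For real $V$, the operator $S(V)$ is unitary on $L^2(\mathbb S^{d-1})$ and $S(V)-1$ is trace class. In \eqref{gamma} the index $j$ labels an orthonormal eigenbasis of $S(V)$. We fix $\xi$ by the Birman--Krein formula: it is the continuous function of $V$ with $\det S(V)=e^{-2\pi i\xi(V)}$ and $\xi(0)=0$.

By a \emph{generic potential} we mean a random series $V=\sum_{k\ge1}\omega_kW_k$, with fixed real $W_k\in L^\infty(\Omega)$, such that:
\begin{itemize}
\item[(A)] $W_1=1_\Omega$, and the only $\rho\in L^1(\Omega)$ with $\int\rho W_k=0$ for all $k$ is $\rho=0$;
\item[(B)] the $\omega_k$ are independent real random variables with densities, and $\sum_k|\omega_k|\|W_k\|_\infty$ is almost surely finite;
\item[(C)] almost surely, $V|_\Omega$ is H\"older continuous near two vertices of $\Omega$ and has different values at these vertices.
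\end{itemize}

\begin{example}
Let $V_0$ be any bounded real function that is H\"older continuous near two vertices, for instance one with compact support in $\Omega$. Put $V=(1+\omega)V_0+\sum_\beta\omega_\beta x^\beta$ on $\Omega$, where the sum runs over all monomials. If the coefficients are independent and uniformly distributed in sufficiently small intervals around $0$, then (A)--(C) hold and $\|V-V_0\|_\infty$ is as small as we like.
\end{example}

For $L>0$ and $\alpha\in[1,2]^d$ let $\Lambda(L,\alpha):=\prod_{i=1}^d(-L\alpha_i/2,L\alpha_i/2)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $V$ be a generic potential, and let $\alpha$ be uniformly distributed in $[1,2]^d$ and independent of $V$. Then
\begin{equation}
\frac{\log D_{\Lambda(L,\alpha)}(V)}{\log N}\longrightarrow-\gamma(V)
\end{equation}
in probability as $L\to\infty$.
\end{theorem}

The upper bound requires no genericity.

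\begin{theorem}\label{thm:upper}
Let $V\in L^\infty(\Omega)$ be real.
\begin{itemize}
\item[(i)] If $\Lambda_L$ is any bounded open set containing $\{|x|<L\}$, then $D_{\Lambda_L}(V)\le L^{-\gamma(V)+o(1)}$ as $L\to\infty$.
\item[(ii)] For every $\eps>0$, the measure of the set of $\alpha\in[1,2]^d$ with $D_{\Lambda(L,\alpha)}(V)\ge N^{-\gamma(V)+\eps}$ tends to $0$ as $L\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
The exponent in these theorems satisfies $\gamma\ge\gamma_0$. Equality holds if and only if the $\theta_j$ can be chosen in $[-\frac12,\frac12]$ with sum $\xi$. Moreover, $\big|\gamma-|\xi|\big|\le\frac14\Tr|S-1|$.
\end{corollary}

\begin{remarks}
(i) The base of the power law is the inverse of the level spacing seen by the impurity. In a typical box this is $N\asymp L^d$, whereas in the $s$-wave problem of \cite{G} it is $L$.

(ii) For a radial potential it is customary to follow each phase continuously in the coupling constant. These branches have sum $\xi$, but they are not minimal in \eqref{gamma} once two of them differ by more than $1$. Since $\gamma$ is continuous, the customary value is then wrong for all sufficiently close generic potentials. Minimisation over integer shifts is familiar from the Basor--Tracy formula for Toeplitz determinants \cite{BT,DIK}.

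(iii) We do not claim the lower bound for each individual potential or each individual box. Theorem \ref{thm:exact} below gives it for any sequence of containers satisfying two spectral conditions. Assumption (C) is used only to exclude the eigenvalue $1$ of $S$.
\end{remarks}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:upper}}

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $G$ for the operator of restriction to $\Omega$. Scalar products are antilinear in the first entry. Consider bounded open sets $\Lambda_n\supset\overline\Omega$ and scales $\eta_n\to0$. We mostly omit the index $n$, and write $\ell:=\log(1/\eta)$ and $D_n:=D_{\Lambda_n}$. Constants $c,C>0$ do not depend on $n$. On $L^2(\Omega)$ define
\[
T_n(z):=G(H-z)^{-1}G^*,\qquad T(z):=G(-\Delta_{\R^d}-z)^{-1}G^*.
\]
The containers enter the proof only through the following two conditions.
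\begin{itemize}
\item[(L)] $\displaystyle\lim_{K\to\infty}\limsup_{n\to\infty}\sup_{K\eta\le t\le1}\|T_n(E+it)-T(E+it)\|_1=0$.
\item[(R)] For each $j\in\Z$, the numbers $s_{j,n}:=(\lambda_{N+j}-E)/\eta$ converge to some $s_j$, and the functions $f_{j,n}:=\eta^{-1/2}G\varphi_{N+j}$ converge in $L^2(\Omega)$ to some $f_j\ne0$. Moreover $s_j<s_{j+1}$, and $s_j\to\pm\infty$ as $j\to\pm\infty$.
\end{itemize}

\begin{theorem}\label{thm:bound}
Assume \textup{(L)}. Then $\limsup_n\ell^{-1}\log D_n(V)\le-\gamma(V)$ for every real $V$.
\end{theorem}

\begin{theorem}\label{thm:exact}
Assume \textup{(L)} and \textup{(R)}, and let $V$ be a generic potential. Then $\ell^{-1}\log D_n(V)\to-\gamma(V)$ in probability.
\end{theorem}

\begin{proposition}\label{prop:cont}
\textup{(i)} If $\Lambda_n\supset\{|x|<L_n\}$ and $L_n\to\infty$, then \textup{(L)} holds with $\eta=L^{-1}\log^2L$.

\textup{(ii)} For every $\eps>0$ there are sets $\mathcal A_L\subset[1,2]^d$ of measure at least $1-\eps$ with the following property. If $L_n\to\infty$ and $\alpha_n\in\mathcal A_{L_n}$, then a subsequence of the boxes $\Lambda(L_n,\alpha_n)$ satisfies \textup{(L)} and \textup{(R)} with $\eta=L^{-d}$.
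\end{proposition}

These three statements are proved in Sections \ref{sec:bound}, \ref{sec:exact} and \ref{sec:cont}.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:upper}]
For the boxes, $\log N=d\log L+O(1)$. Suppose that Theorem \ref{thm:main} fails. Then there are $\eps>0$ and $L_n\to\infty$ such that the event $|\log D/\log N+\gamma|>\eps$ has probability greater than $2\eps$. By Fubini's theorem there are $\alpha_n\in\mathcal A_{L_n}$ for which its probability with respect to $V$ exceeds $\eps$. This contradicts Proposition \ref{prop:cont}(ii) and Theorem \ref{thm:exact}. Theorem \ref{thm:upper}(ii) follows in the same way from Theorem \ref{thm:bound}. Theorem \ref{thm:upper}(i) follows from Theorem \ref{thm:bound} and Proposition \ref{prop:cont}(i).
\end{proof}

\section{Analysis of the model operator}

\subsection{The scattering matrix}
We recall standard facts of stationary scattering theory \cite{Y}. The compact operators $T(z)$ have norm limits $T_\pm=T(E\pm i0)$, and
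\[
T_+-T_-=2\pi iFF^*,\qquad (Ff)(x)=c_E\int_{\mathbb S^{d-1}}e^{i\sqrt E\,\omega\cdot x}f(\omega)\dd\omega\quad(x\in\Omega).
\]
The operator $F$ is injective and Hilbert--Schmidt. It depends smoothly on $E$, with $\|F\|_2^2=cE^{d/2-1}$. Since $d\le3$, the spectral theorem therefore gives $\|T(E+it)-T_+\|_1\to0$ as $t\downarrow0$.

For real $V$ the operators $1+T_\pm V$ are invertible, and this persists for nearby complex $V$. For such $V$ put
\[
\tau_\pm:=V(1+T_\pm V)^{-1},\qquad T^V_\pm:=(1+T_\pm V)^{-1}T_\pm,\qquad F_V:=(1+T_+V)^{-1}F.
\]
Then $S(V)^{\pm1}=1\mp2\pi iF^*\tau_\pm F$. This continues $S$, and with it $\xi$, holomorphically to a complex ball around each real potential. For real $V$ the resolvent identity gives $T_+^V-T_-^V=2\pi iF_VF_V^*$ and
\begin{equation}\label{chain}
S(V+W)=S(V)\big(1-2\pi iF_V^*WF_{V+W}\big),\qquad F_V=(1+T^V_+W)F_{V+W}.
\end{equation}
Differentiating the first identity yields
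\begin{equation}\label{BS}
\xi(V)=\int_0^1\Tr\big(VF_{sV}F_{sV}^*\big)\dd s .
\end{equation}

Throughout, $\sigma\in(-\frac12,\frac12)$. For real or complex $V$, let $\theta_j^\sigma$ be the branch of $\theta_j$ with $\sigma-\frac12\le\Re\theta_j^\sigma<\sigma+\frac12$, counted with algebraic multiplicity. Define
\begin{equation}
q_\sigma(V):=\xi(V)-\sum_j\theta_j^\sigma\in\Z,\qquad\gamma_\sigma(V):=\Re\sum_j(\theta_j^\sigma)^2+2\sigma q_\sigma(V).
\end{equation}
For real $V$ and $\sigma=0$ this agrees with \eqref{gamma0}. The integer $q_\sigma$ is a version of the spectral flow of $S$ studied by Pushnitski \cite{P}.

Call $\sigma$ \emph{regular} for $V$ if no $\Re\theta_j^\sigma$ equals $\sigma-\frac12$. The other values of $\sigma$ form a locally finite subset of $(-\frac12,\frac12)$. If $\sigma$ is regular for $V$, it is regular in a complex neighbourhood of $V$. There $q_\sigma$ is constant, and the $\theta_j^\sigma$ are the eigenvalues of a holomorphic trace class logarithm $\Theta_\sigma=-\frac1{2\pi i}\log S$. In particular $\gamma_\sigma$ is pluriharmonic there.

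\begin{lemma}\label{lem:gamma}
On real potentials, $\gamma=\sup_\sigma\gamma_\sigma$, and $\gamma=\gamma_\sigma$ whenever $q_\sigma=0$. The function $\gamma$ is continuous. The integer $q_\sigma(V)$ is non-increasing in $\sigma$ and non-decreasing in $V$.
\end{lemma}

\begin{proof}
If $x$ is admissible in \eqref{gamma}, then
\begin{equation}\label{dual}
\sum_jx_j^2=2\sigma\xi+\sum_j\big((x_j-\sigma)^2-\sigma^2\big)\ge2\sigma\xi+\sum_j\big(\dist(\theta_j-\sigma,\Z)^2-\sigma^2\big)=\gamma_\sigma,
\end{equation}
with equality if $|x_j-\sigma|\le\frac12$ for all $j$. As $\sigma$ increases, $q_\sigma$ drops by one for each phase that leaves the window $[\sigma-\frac12,\sigma+\frac12)$ at its lower end. Hence equality is attained for some $\sigma$ and $x$, unless $q_\sigma$ is always positive or always negative.

If $q_\sigma$ is always positive, it equals a constant $m$ for $\sigma$ near $\frac12$. The $\theta_j^\sigma$ then lie in $[0,1)$ and do not depend on $\sigma$. Adding $1$ to $m$ arbitrarily small ones shows that $\gamma\le\sum_j(\theta_j^\sigma)^2+m=\lim_{\sigma\uparrow1/2}\gamma_\sigma$. The negative case is symmetric.

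The terms of the last sum in \eqref{dual} are $1$-Lipschitz in $\theta_j$ and bounded by $\dist(\theta_j,\Z)$. Since $S-1$ is continuous in trace norm, the $\gamma_\sigma$ are equicontinuous in $V$. Finally, \eqref{chain} shows that along $V+sW$ an analytic eigenphase with unit eigenvector $f$ has velocity $\langle F_Vf,WF_Vf\rangle$. This is non-negative if $W\ge0$, which gives the monotonicity in $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The function $\sigma\mapsto\gamma_\sigma$ is continuous, with non-increasing slope $2q_\sigma$. It is maximal at $0$ exactly when $q_{0-}\ge0\ge q_{0+}$, which is the stated condition. Also, \eqref{dual} gives $|\gamma_\sigma-2\sigma\xi|\le\sum_j\dist(\theta_j,\Z)\le\frac14\Tr|S-1|$.
\end{proof}

\subsection{Local spectral measures}
From here to the end of Section \ref{sec:exact} we assume (L). Put $T_n^V(z):=G(H+V-z)^{-1}G^*$ and, for real $V$, $\nu^V(J):=G1_J(H+V)G^*$. The notation $\eta\ll t\ll1$ refers to any sequence $t=t_n$ with $t/\eta\to\infty$ and $t\to0$. We fix $K\ge1$ and write
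\[
E_*:=E+K\eta,\qquad a:=E_*-\lambda,\qquad A:=(E_*-H)|_{\ran P}.
\]

\begin{lemma}\label{lem:local}
The following hold for real $V$ and large $n$. The bounds are locally uniform in $V$.
\begin{itemize}
\item[(i)] $\|T_n^V(E+it)-T_+^V\|_1$ is bounded for $\eta\le t\le1$, and tends to $0$ if $\eta\ll t\ll1$.
\item[(ii)] $\int|\lambda-E-it|^{-2}\Tr\nu^V(\mathrm d\lambda)\le C/t$ for $\eta\le t\le1$.
\item[(iii)] If $\eta\ll r\ll1$ and $J$ is a bounded interval, then $r^{-1}\nu^V(E+rJ)\to|J|F_VF_V^*$ in trace norm.
\item[(iv)] Let $\Pi_a$, $a>0$, be operators on an auxiliary Hilbert space that are bounded and uniformly continuous in trace norm as a function of $\log a$. Then, in trace norm,
\[
\int_{\lambda\le E}\Pi_a\otimes\frac{\nu^V(\mathrm d\lambda)}a=\int_\eta^1\Pi_a\frac{\mathrm da}a\otimes F_VF_V^*+o(\ell).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $t\ge K'\eta$ with $K'$ large, (i) follows from (L) and the identity
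\[
T_n^V-T_+^V=(1+T_nV)^{-1}(T_n-T_+)(1+VT_+)^{-1}.
\]
Taking imaginary parts gives (ii) in this range. The spectral theorem extends both bounds to $\eta\le t\le K'\eta$.

For (iii), let $\tilde\nu(J):=r^{-1}\nu^V(E+rJ)$. By (i), $\int\phi\dd\tilde\nu\to F_VF_V^*\int\phi\dd s$ in trace norm for $\phi(s)=(s-z)^{-1}-(s-z')^{-1}$ with $z,z'\in i\R\setminus\{0\}$. The functions $(1+s^2)\phi$ span a dense subspace of $C(\R\cup\{\infty\})$, and $(1+s^2)^{-1}\tilde\nu$ has bounded total trace by (ii). So the convergence holds for all $\phi\in C_c(\R)$, and by positivity for $\phi=1_J$.

For (iv), divide the range of $\log a$ into intervals of length $h$. The integral of $\nu^V/a$ over each is bounded in trace norm by (ii). By (iii) it equals $hF_VF_V^*+o(1)$, uniformly on all but $o(\ell)$ of the intervals. Let $n\to\infty$ and then $h\to0$.
\end{proof}

\subsection{The model operator}
For a real or complex potential $V$ as above, define on $\ran P$
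\begin{equation}\label{model}
M:=\frac1{2\pi}\sum_\pm e^{\pm i\pi\sigma}\int_0^\infty\frac{A^\sigma}{A\pm it}\,PG^*\tau_\pm G\,\frac{A^\sigma}{A\pm it}\,\frac{\mathrm dt}{t^{2\sigma}}.
\end{equation}
By Lemma \ref{lem:local}(ii), $\Tr\nu^0(\{\lambda\le E:a\le r\})\le Cr$. Summation over dyadic ranges of $a$ gives
\begin{equation}\label{HS}
\|GA^\sigma(A+t)^{-1}\|_2^2\le
\begin{cases}C(t+\eta)^{2\sigma-1},&0\le t\le1,\\ Ct^{-2},&t\ge1.\end{cases}
\end{equation}
Thus, for fixed $K'$, the ranges $t\le K'\eta$ and $t\ge1/K'$ contribute $O(1)$ to \eqref{model} in trace norm. Between them the integrand is $O(1/t)$.

\begin{lemma}\label{lem:model}
Let $\sigma$ be regular for $V$, and let $Y=Y_n$ be operators on $\ran P$ with $\|Y-1-M\|_1=o(\ell)$. Then
\[
\limsup_{n\to\infty}\ell^{-1}\log|\det Y|\le2\sigma\Re\xi(V)-\gamma_\sigma(V).
\]
\end{lemma}

\begin{proof}
Rotate the contours in \eqref{model} to $t=\mp ir$, $r>0$. This gives
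\begin{equation}\label{Z}
M=Z^*(1\otimes\tau)Z,\qquad\tau:=\frac{e^{2\pi i\sigma}\tau_+-e^{-2\pi i\sigma}\tau_-}{2\pi i},\qquad(Zf)(r):=G\frac{(A/r)^\sigma}{A+r}f,
\end{equation}
where $Z$ maps $\ran P$ to $L^2(\R_+)\otimes L^2(\Omega)$. Let $\phi_a(r):=\sqrt a\,(a/r)^\sigma/(a+r)$. These are the unitary dilates of one vector in $L^2(\R_+)$. With $B:=FF^*$, Lemma \ref{lem:local}(iv) gives
\[
ZZ^*=\int_{\lambda\le E}|\phi_a\rangle\langle\phi_a|\otimes\frac{\nu^0(\mathrm d\lambda)}a=\mathsf C\otimes B+o(\ell),\qquad\mathsf C:=\int_\eta^1|\phi_a\rangle\langle\phi_a|\frac{\mathrm da}a .
\]
By polar decomposition, an isometry carries $M$ to $(ZZ^*)^{1/2}(1\otimes\tau)(ZZ^*)^{1/2}$. We apply the Powers--St\o rmer inequality \cite{PS}, which says that $\|X_1^{1/2}-X_2^{1/2}\|_2^2\le\|X_1-X_2\|_1$ for $X_1,X_2\ge0$. Since $\Tr\mathsf C=O(\ell)$, it yields
\begin{equation}\label{detY}
\det Y=\det(1+\mathsf C\otimes\mathsf D+\mathsf E),\qquad\mathsf D:=B^{1/2}\tau B^{1/2},\qquad\|\mathsf E\|_1=o(\ell).
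\end{equation}
The non-zero eigenvalues of $\mathsf D$ are those of
\[
F^*\tau F=\frac{e^{2\pi i\sigma}(S-1)+e^{-2\pi i\sigma}(S^{-1}-1)}{4\pi^2},
\]
that is, the numbers $(\cos2\pi(\theta_j-\sigma)-\cos2\pi\sigma)/(2\pi^2)$.

The non-zero eigenvalues of $\mathsf C$ are those of the kernel $\langle\phi_a,\phi_b\rangle$ on $L^2([\eta,1],\mathrm da/a)$. In the variable $\log a$ this is a convolution truncated to an interval of length $\ell$, with symbol
\[
\kappa(p)=\Big|\int_\R\frac{e^{(\sigma-ip)x}}{2\cosh(x/2)}\dd x\Big|^2=\frac{2\pi^2}{\cosh2\pi p+\cos2\pi\sigma}.
\]
In particular $0\le\mathsf C\le\kappa(0)$. Moreover,
\[
\det(1+\kappa(p)\mathsf D)=\prod_j\frac{\cosh2\pi p+\cos2\pi(\theta_j^\sigma-\sigma)}{\cosh2\pi p+\cos2\pi\sigma},
\]
and no factor vanishes because $\sigma$ is regular. Hence $1+\mathsf C\otimes\mathsf D$ has a uniformly bounded inverse, and \eqref{detY} gives $|\det Y|\le e^{o(\ell)}|\det(1+\mathsf C\otimes\mathsf D)|$. The first Szeg\H o theorem for truncated convolutions, applied to the function $x\mapsto\log|\det(1+x\mathsf D)|$, shows that
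\[
\ell^{-1}\log|\det(1+\mathsf C\otimes\mathsf D)|\longrightarrow\frac1{2\pi}\int_\R\log|\det(1+\kappa(p)\mathsf D)|\dd p .
\]
For $|\Re b|<\frac12$, differentiation in $b$ gives
\[
\frac1{2\pi}\int_\R\log\frac{\cosh2\pi p+\cos2\pi b}{\cosh2\pi p+\cos2\pi\sigma}\dd p=\sigma^2-b^2 .
\]
So the limit equals $\Re\sum_j\big(2\sigma\theta_j^\sigma-(\theta_j^\sigma)^2\big)=2\sigma\Re\xi-\gamma_\sigma$.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}\label{sec:bound}

The spectral shift function enters through the following finite-volume sum rule.

\begin{lemma}\label{lem:friedel}
Let $V$ be real. There is $K_0$ such that $|\mu_j(sV)-E|\le K_0\eta$ for $j\in\{N,N+1\}$, $s\in[0,1]$ and large $n$. Let $\phi=\phi_n$ be $C^1$ functions with
\[
\phi'(\lambda)=\frac1{|\lambda-E|+\eta}+O\Big(\frac\eta{(|\lambda-E|+\eta)^2}\Big)\qquad\text{for }\lambda\le E+K_0\eta .
\]
Then $\sum_{j\le N}\big(\phi(\mu_j(V))-\phi(\lambda_j)\big)=\xi(V)\ell+o(\ell)$.
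\end{lemma}

\begin{proof}
Since $F\ne0$, Lemma \ref{lem:local}(iii) implies $\lambda_N,\lambda_{N+1}=E+O(\eta)$. For eigenvalues in a bounded range, the Feynman--Hellmann formula and Lemma \ref{lem:local}(ii) give
\begin{equation}\label{velocity}
\Big|\frac{\mathrm d}{\mathrm ds}\mu_j(V'+sW)\Big|\le\|W\|_\infty\|G\psi_j\|^2\le C\|W\|_\infty\big(|\mu_j-E|+\eta\big),
\end{equation}
locally uniformly in the real potential $V'+sW$. Gronwall's inequality proves the first claim.

Eigenvalues within $K_0\eta$ of $E$ contribute $O(1)$ to the derivative of the sum, and so does the error in $\phi'$. Hence, for almost every $s$,
\[
\frac{\mathrm d}{\mathrm ds}\sum_{j\le N}\phi(\mu_j(sV))=\Tr\Big(V\int_{\lambda\le E}\frac{\nu^{sV}(\mathrm d\lambda)}{E+\eta-\lambda}\Big)+O(1).
\]
The right side is $O(\ell)$ uniformly in $s$. By Lemma \ref{lem:local}(iv) it equals $\ell\Tr(VF_{sV}F_{sV}^*)+o(\ell)$. Integrate and use \eqref{BS}.
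\end{proof}

With $R(z):=(H-z)^{-1}$, the resolvent identity reads
\begin{equation}\label{res}
(H+V-z)^{-1}=R(z)-R(z)G^*\tau_n(z)GR(z),\qquad\tau_n(z):=V-VT_n^V(z)V .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $\sigma\ne0$ be regular for $V$ and take $K=1$. Write $\lambda-E+i\eta=\rho e^{i\vartheta}$ with $0<\vartheta<\pi$, and define
\[
g(\lambda):=-\frac{\Im(\lambda-E+i\eta)^{-2\sigma}}{\sin2\pi\sigma}=\rho^{-2\sigma}\frac{\sin2\sigma\vartheta}{\sin2\pi\sigma}>0 .
\]
On $\ran P$ let $Y:=g(H)^{-1/2}Pg(H+V)Pg(H)^{-1/2}$. Since $g(H+V)\ge Qg(H+V)Q$, Lemma \ref{lem:friedel} with $\phi=(2\sigma)^{-1}\log g$ gives
\begin{equation}\label{weighted}
\det Y\ge D_n(V)\prod_{j\le N}\frac{g(\mu_j)}{g(\lambda_j)}=D_n(V)\,e^{2\sigma\xi(V)\ell+o(\ell)}.
\end{equation}

Put $z_\pm:=E\pm i(t+\eta)$. Euler's beta integral shows that
\[
g(\mu)-g(\lambda)=-\frac1{2\pi}\sum_\pm e^{\pm i\pi\sigma}\int_0^\infty\Big(\frac1{\mu-z_\pm}-\frac1{\lambda-z_\pm}\Big)\frac{\mathrm dt}{t^{2\sigma}}.
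\]
For $\lambda\le E$ we have $g(\lambda)^{-1/2}=a^\sigma\chi(\lambda)$ with $\chi=1+O(\eta/a)$. By \eqref{res}, $Y=1+\chi(H)M'\chi(H)$, where $M'$ is \eqref{model} with $A\pm it$ replaced by $z_\pm-H$ and $\tau_\pm$ by $\tau_n(z_\pm)$.

We have $|z_\pm-\lambda|\asymp a+t$ for $\lambda\le E$. By Lemma \ref{lem:local}(i), $\tau_n(z_\pm)$ is bounded and tends to $\tau_\pm$ for $\eta\ll t\ll1$. So the estimates following \eqref{HS} apply to $M'$, and the integrands of $M$ and $M'$ differ by $o(1/t)$ for $\eta\ll t\ll1$. Thus $\|M'-M\|_1=o(\ell)$.

In \eqref{Z} we have $\|Z\|_2^2=O(\ell)$ and $\|Z(\chi(H)-1)\|_2^2=O(1)$, so the factors $\chi(H)$ change $M$ by $O(\ell^{1/2})$ in trace norm. Lemma \ref{lem:model} and \eqref{weighted} now give $\limsup\ell^{-1}\log D_n(V)\le-\gamma_\sigma(V)$. Take the supremum over $\sigma$ and use Lemma \ref{lem:gamma}.
\end{proof}

\section{Proof of Theorem \ref{thm:exact}}\label{sec:exact}

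In this section we assume (L) and (R), and write $u_n:=\ell^{-1}\log|D_n|$. Let $\mathcal O$ be the set of real potentials with $\liminf_n(\mu_{N+1}-\mu_N)/\eta>0$. It contains $0$ by (R), and it is open by \eqref{velocity}.

\subsection{Complex potentials}

\begin{proposition}\label{prop:complex}
\textup{(i)} Every $V_0\in\mathcal O$ is the centre of a complex ball $U\subset L^\infty(\Omega)$ to which $D_n$ extends holomorphically for large $n$, with $u_n\le C$. If $V\in U$ and $\sigma$ is regular for $V$, then $\limsup_nu_n(V)\le-\gamma_\sigma(V)$.

\textup{(ii)} There is $r_0>0$ such that every real $V$ with $\|V\|_\infty<r_0$ lies in $\mathcal O$ and satisfies $u_n(V)\to-\gamma(V)$.
\end{proposition}

\begin{proof}
(i) Take $K_0$ from Lemma \ref{lem:friedel} for $V_0$, and let $K=K_0+1$. By (R) we can choose $E'\in(\mu_N(V_0),\mu_{N+1}(V_0))$ at distance at least $c\eta$ from the spectra of $H$ and $H+V_0$. Let $\Gamma$ be the positively oriented boundary of the rectangle $[-\|V_0\|_\infty-2,E']+i[-1,1]$. For $z\in\Gamma$ put $y:=\max(|\Im z|,\eta)$ on the right side and $y:=1$ elsewhere. Then $|z-E-iy|\le Cy$, and $|\lambda-z|\ge c|\lambda-E-iy|$ for $\lambda$ in either spectrum. Since also $|E'-E|\le K_0\eta$, Lemma \ref{lem:local}(i),(ii) gives, for $V=V_0$,
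\begin{equation}\label{contour}
\sup_{z\in\Gamma}\|T_n^V(z)-T_+^V\|_1\le C,\qquad T_n^V(E'\pm it)\to T_\pm^V\quad\text{for }\eta\ll t\ll1 .
\end{equation}
Now use the Neumann series in $T_n^V=(1+T_n^{V_0}(V-V_0))^{-1}T_n^{V_0}$. It provides a ball $U$, independent of $n$ and $\sigma$, on which $\Gamma$ avoids the spectrum of $H+V$ and \eqref{contour} holds. The Riesz projection $Q$ of $H+V$ for $\Gamma$ is holomorphic on $U$ and has rank $N$. Hence $D_n(V)=\det(PQP|_{\ran P})$ is the required extension.

Define
\[
Y:=A^\sigma PQ(E_*-H-V)^{-2\sigma}PA^\sigma,\qquad\Xi_n(V):=\Tr\log A-\Tr\big(Q\log(E_*-H-V)\big),
\]
where functions of $H+V$ are taken on $\ran Q$. Then
\begin{equation}\label{DY}
D_n(V)=e^{-2\sigma\Xi_n(V)}\det Y .
\end{equation}
The derivative of $\Xi_n$ in the direction $W$ is
\[
-\frac1{2\pi i}\oint_\Gamma\frac{\Tr\big(W(T_n^V(z)-T_+^V)\big)}{E_*-z}\dd z=O(\ell)\|W\|_\infty .
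\]
Lemma \ref{lem:friedel}, applied to $\phi(\lambda)=-\log(E_*-\lambda)$ continued linearly beyond $E'$, gives $\Xi_n/\ell\to\xi$ at the real points of $U$. By Vitali's theorem the same holds on all of $U$.

By \eqref{res},
\begin{equation}\label{Ycontour}
Y=1_{(-\infty,E')}(H)P+\frac1{2\pi i}\oint_\Gamma A^\sigma PR(z)G^*\tau_n(z)GR(z)A^\sigma\frac{\mathrm dz}{(E_*-z)^{2\sigma}}.
\end{equation}
The first term differs from the identity on $\ran P$ by a projection of bounded rank. By \eqref{HS} and \eqref{contour}, the integrand is $O(1/y)$ in trace norm, uniformly on $U$. For $z=E'\pm it$ with $\eta\ll t\ll1$, it agrees with the corresponding integrand in \eqref{model} up to $o(1/t)$. Thus $\|Y-1\|_1\le C\ell$ and $\|Y-1-M\|_1=o(\ell)$. The first bound, with $\sigma=0$, gives $u_n\le C$. The second, with Lemma \ref{lem:model} and \eqref{DY}, completes the proof of (i).

(ii) Take $V_0=0$ and $\sigma=0$. The first term of \eqref{Ycontour} is then the identity, and $\|\tau_n(z)\|\le C\|V\|_\infty$. For $f\in\ran P$ and $z\in\Gamma$,
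\[
\|GR(z)f\|^2\le C\|GA^{-1/4}(A+y)^{-1/2}\|_2^2\,\|A^{1/4}(A+y)^{-1/2}f\|^2\le\frac C{\sqrt y}\Big\langle f,\frac{\sqrt A}{A+y}f\Big\rangle .
\]
The integral of this over $\Gamma$ is at most $C\|f\|^2$. Hence $\|Y-1\|\le C\|V\|_\infty$, and $D_n$ has no zeros in a fixed complex ball around $0$. Shrink this ball so that $\sigma=0$ is regular and $q_0=0$ on it.

On each complex disc through $0$ in this ball, the $u_n$ are harmonic, bounded above, and vanish at $0$. By Harnack's inequality they form a normal family. Every limit is at most the harmonic function $-\gamma_0$ and agrees with it at $0$, so it equals $-\gamma_0$. Finally, $\gamma_0=\gamma$ at the real points by Lemma \ref{lem:gamma}.
\end{proof}

\subsection{The non-crossing rule}
Let $\X_k$ be the real span of $W_1,\dots,W_k$, and let $\X$ be the closure of $\bigcup_k\X_k$ in $L^\infty(\Omega)$. Call a subset of $\X$ \emph{thin} if it is covered by countably many closed sets, each of which meets all translates of some $\X_k$ in Lebesgue null sets. A thin set has probability zero by (B) and Fubini's theorem. It has empty interior by Baire's theorem.

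Let $\Sigma$ be the set of $V\in\X$ such that $V\notin\mathcal O$ or $S(V)$ has a multiple eigenvalue other than $1$. The next lemma is a form of the von Neumann--Wigner rule; compare \cite{T}.

\begin{lemma}\label{lem:cross}
For every $W\in\bigcup_k\X_k$, the set $\Sigma+\R W$ is thin.
\end{lemma}

\begin{proof}
\emph{Step 1: multiple eigenphases.} Let $S(V)f=e^{-2\pi i\theta}f$ with $\theta\notin\Z$, and put $\psi=F_Vf$. Then $\psi+T_+V\psi=Ff$ and $(e^{-2\pi i\theta}-1)f=-2\pi iF^*V\psi$. Eliminating $f$, we see that for $s=-\pi\cot\pi\theta$ the function $\psi$ lies in the kernel of
\begin{equation}\label{pencil1}
\mathcal L(s,V):=1+\mathcal T(s)V,\qquad\mathcal T(s):=\Re T_++sFF^* .
\end{equation}
Since $F_V$ is injective, a multiple eigenvalue gives a kernel of dimension at least $2$.

\emph{Step 2: multiple levels.} Lemma \ref{lem:local}(ii) implies
\begin{equation}\label{tail}
\sum_{l:\,|s_{l,n}|>b}\|f_{l,n}\|^2/s_{l,n}^2\le C/b\qquad(1\le b\le1/\eta).
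\end{equation}
For every $K'$ we have
\[
T_n(E+\eta s)=T_n(E+iK'\eta)+\sum_l\Big(\frac1{s_{l,n}-s}-\frac1{s_{l,n}-iK'}\Big)|f_{l,n}\rangle\langle f_{l,n}| .
\]
By (L), the first term is eventually as close to $T_+$ as we wish if $K'$ is large. Fix $j$. By (R) and \eqref{tail}, the norm limit
\[
\mathcal T(s):=\lim_{n\to\infty}\Big(T_n(E+\eta s)-\frac{|f_{j,n}\rangle\langle f_{j,n}|}{s_{j,n}-s}\Big)
\]
therefore exists locally uniformly for $s_{j-1}<\Re s<s_{j+1}$. For real $s$ it is compact and self-adjoint. On $L^2(\Omega)\oplus\C$ define
\begin{equation}\label{pencil2}
\mathcal L(s,V)(\psi,c):=\big(\psi+\mathcal T(s)V\psi-cf_j,\ \langle f_j,V\psi\rangle-(s-s_j)c\big).
\end{equation}

Let $V\notin\mathcal O$. By Lemma \ref{lem:friedel}, along a subsequence $(\mu_N-E)/\eta$ and $(\mu_{N+1}-E)/\eta$ have a common limit $s$. Choose $j$ with $s_{j-1}<s<s_{j+1}$. Let $\Psi$ be one of the two normalised eigenfunctions, with eigenvalue $E+\eta s'$. Then $\psi:=\eta^{-1/2}G\Psi$ and $c_l:=\langle\varphi_{N+l},\Psi\rangle$ satisfy
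\begin{equation}\label{coeff}
(s'-s_{l,n})c_l=\langle f_{l,n},V\psi\rangle,\qquad\psi=\sum_lc_lf_{l,n}.
\end{equation}
The norm of $\psi$ is bounded by Lemma \ref{lem:local}(ii). Since $\mathcal T(s)$ is compact, $(\psi,c_j)$ converges along a further subsequence to an element of $\ker\mathcal L(s,V)$. By \eqref{coeff} and \eqref{tail}, the sequence $(c_l)$ converges in $\ell^2$, and its limit is a linear function of this element. The two limit sequences are orthonormal. Hence $\dim\ker\mathcal L(s,V)\ge2$.

\emph{Step 3: transversality.} Let $\mathcal L$ be one of the countably many families \eqref{pencil1}, \eqref{pencil2}. In the first case, omit the component $c$ below. Suppose that $\ker\mathcal L(s_0,V_0)$ has a basis $(\psi^p,c^p)$, $1\le p\le m$, with $m\ge2$. The $\psi^p$ are linearly independent, because $f_j\ne0$. They solve $(-\Delta+V_0-E)\psi=0$ in $\Omega$, because $(-\Delta-E)\mathcal T(s)=1$ and $(-\Delta-E)f_j=0$ in the sense of distributions. In particular they are continuous.

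The operator $\mathcal L$ is the identity plus a compact operator. A direct computation shows that the vectors $(V_0\psi^p,-c^p)$ are linearly independent and orthogonal to the range of $\mathcal L(s_0,V_0)$, so they span its cokernel. The Schur complement is a smooth $m\times m$ matrix function near $(s_0,V_0)$, which vanishes wherever the kernel still has dimension $m$. Its derivative at $(s_0,V_0)$ in the direction of a potential $W'$ has entries
\[
\langle V_0\psi^p,\mathcal T(s_0)W'\psi^{p'}\rangle-\overline{c^p}\langle f_j,W'\psi^{p'}\rangle=-\langle\psi^p,W'\psi^{p'}\rangle .
\]

By unique continuation, $\psi^2/\psi^1$ is not constant on any ball on which $\psi^1\ne0$, so it takes at least three values. Three distinct rank-one orthogonal projections on $\C^2$ are linearly independent. Thus the matrices $(\overline{\psi^p(x)}\psi^{p'}(x))_{p,p'\le2}$, $x\in\Omega$, span a real space of dimension at least $3$. By (A), the derivative has real rank at least $3$ on some $\X_k$, and we may assume $W\in\X_k$.

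Hence, in a closed neighbourhood of $(s_0,V_0)$, the points with an $m$-dimensional kernel lie in the zero set of an $\R^3$-valued map $h$ that is a submersion in the directions of $\X_k$. For each $b$, the set $\{V+\lambda W:h(s,V)=0\text{ for some }s,\ |\lambda|\le b\}$ is closed. Its intersection with any translate of $\X_k$ lies in a smooth image of a manifold of dimension $\dim\X_k-1$, and so is null. Since $\X$ is separable, countably many neighbourhoods suffice for each $m$.
\end{proof}

We abbreviate $V+\zeta1_\Omega$ to $V+\zeta$, and define
\begin{gather*}
\mathcal P_\pm:=\{V\in\X:\pm q_\sigma(V)>0\text{ for all }\sigma\},\qquad\mathcal M:=\X\setminus(\mathcal P_+\cup\mathcal P_-),\\
\mathcal G:=\{V\in\X\cap\mathcal O:q_\sigma(V)=0\text{ for some regular }\sigma\}.
\end{gather*}

\begin{lemma}\label{lem:connected}
Every line $V+\R$ in $\X$ meets $\mathcal M$ in a non-empty open interval. The points above this interval lie in $\mathcal P_+$, and those below it lie in $\mathcal P_-$. The set $\mathcal G$ is open and connected, and it contains $0$ and $\mathcal M\setminus\Sigma$.
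\end{lemma}

\begin{proof}
By monotonicity in $\sigma$, it suffices to use regular $\sigma$ in the definition of $\mathcal P_\pm$. So these sets are closed, and they are clearly disjoint. By Lemma \ref{lem:gamma}, $\mathcal P_+$ is stable under increasing $V$ and contains no $V\le0$. The symmetric statement holds for $\mathcal P_-$. A line $V+\R$ is therefore contained in neither set, and being connected it is not contained in their union. This proves the first two claims. The projection of $\mathcal M$ onto $\X/\R1_\Omega$ is thus open and surjective with connected fibres, so $\mathcal M$ is connected.

The set $\mathcal G$ is open, contains $0$, and lies in $\mathcal M$. If $V\notin\Sigma$, all jumps of $\sigma\mapsto q_\sigma(V)$ have size one. Hence $\mathcal M\setminus\Sigma\subset\mathcal G$, and $\mathcal G$ is dense in $\mathcal M$.

Take two points of $\mathcal G$ in an open ball contained in $\mathcal M$. After moving one slightly, their difference $W$ lies in some $\X_k$. By Lemma \ref{lem:cross}, an arbitrarily small translate of the segment between them avoids $\Sigma$. So $\mathcal G$ meets every such ball in a connected dense set. Since $\mathcal M$ is connected, so is $\mathcal G$.
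\end{proof}

\subsection{The maximum principle}
On $\mathcal P_\pm$ the supremum in Lemma \ref{lem:gamma} is not attained, and the ordinary maximum principle is not available. On the other hand, the eigenvalues of $S$ then accumulate at $1$ from one side only, as in the inside--outside duality of \cite{EP}. The next lemma exploits this.

\begin{lemma}\label{lem:hopf}
Let $V\in\mathcal P_\pm$ with $\ker(S(V)-1)=\{0\}$. Let $v$ be subharmonic near $0\in\C$, with $v(0)=-\gamma(V)$. Suppose that $v(\zeta)\le-\gamma_\sigma(V+\zeta)$ whenever $\sigma$ is regular for $V+\zeta$. Then $v(\zeta)=-\gamma(V+\zeta)$ for all small real $\zeta$ with $\pm\zeta>0$.
\end{lemma}

\begin{proof}
We treat $\mathcal P_+$. For $\mathcal P_-$, reverse the signs of $\theta$, $\sigma$ and $\zeta$. Choose a regular $\sigma_0$ such that $q_\sigma(V)$ equals a constant $m$ for $\sigma\ge\sigma_0$. Put $\Theta(\zeta):=\Theta_{\sigma_0}(V+\zeta)$, and call its eigenvalues $\theta_j(\zeta)$. The operator $\Theta(0)$ is self-adjoint and injective, with spectrum in $[0,\sigma_0+\frac12-\delta]$ for some $\delta>0$. Define
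\[
\beta(\zeta):=\Re\Tr\Theta(\zeta)^2+m,\qquad p(\zeta):=\sum_j\max(-\Re\theta_j(\zeta),0).
\]
The function $\beta$ is harmonic, and $\beta(0)=\gamma(V)$. Replacing $\theta_j$ by $\theta_j+1$ changes the expression for $\gamma_\sigma$ by $2\Re\theta_j+1-2\sigma\ge2\Re\theta_j$. Letting $\sigma\uparrow\frac12$, we obtain
\begin{equation}\label{w}
\sup_{\sigma\text{ regular}}\gamma_\sigma(V+\zeta)\ge\beta(\zeta)-2p(\zeta).
\end{equation}
So the subharmonic function $w:=v+\beta$ satisfies $w\le2p$ and $w(0)=0$.

\emph{Claim 1: $p(\zeta)=o(|\zeta|)$.} Let $\Pi$ be the orthogonal projection onto the span of the root vectors for finitely many eigenvalues of $\Theta(\zeta)$ with negative real part. The sum of the corresponding numbers $-\Re\theta_j$ is
\[
0\le-\Re\Tr\Pi\Theta(\zeta)=-\Tr\Pi\Theta(0)-\Re\big(\zeta\Tr\Pi\Theta'(0)\big)+O(|\zeta|^2).
\]
Hence $0\le\Tr\Pi\Theta(0)=O(|\zeta|)$. As $\Theta(0)$ is injective, $\Pi\to0$ strongly as $\zeta\to0$, however $\Pi$ is chosen. Since $\Theta'(0)$ is trace class, $\Tr\Pi\Theta'(0)\to0$, and the claim follows.

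\emph{Claim 2: $p=0$ on a disc $\mathbb D=\{\Re\zeta^{-1}>C\}$.} Let $\theta$ be an eigenvalue of $\Theta(\zeta)$ with $\Re\theta<0$ and eigenvector $f$, and put $\psi:=F_{V+\zeta}f\ne0$. The spectrum of $\Theta(0)-\theta$ lies in the strip $0<\Re x\le1-\delta$. By \eqref{chain},
\[
(e^{-2\pi i\theta}-S(V))f=-2\pi i\zeta S(V)F_V^*\psi,\qquad\psi+\zeta T_+^V\psi=F_Vf .
\]
Eliminating $f$ gives
\[
-\zeta^{-1}\psi=\big(\Re T_+^V+\pi F_V\cot\pi(\Theta(0)-\theta)\,F_V^*\big)\psi .
\]
In the strip, $\Re\cot\pi x$ is non-negative for $\Re x\le\frac12$ and bounded otherwise. Taking the real part of the scalar product with $\psi$, we get $\Re\zeta^{-1}\le C$. This proves the claim.

Thus $w\le0$ on $\mathbb D$, and $0\in\partial\mathbb D$. If $w\not\equiv0$ on $\mathbb D$, then $w<0$ there. Comparison with a logarithm on an annulus, as in Hopf's lemma, then gives $w\le-c\dist(\cdot,\partial\mathbb D)$ on $\mathbb D$. Together with Claim 1, this bounds the mean of $w$ over $|\zeta|=r$ by $-c'r+o(r)$, contradicting $w(0)=0$. Hence $v=-\beta$ on $\mathbb D$. For real $\zeta\in\mathbb D$, Lemma \ref{lem:gamma} and \eqref{w} give $v(\zeta)\le-\gamma(V+\zeta)\le-\beta(\zeta)$, so equality holds.
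\end{proof}

The kernel condition is supplied by a theorem of Elschner and Hu \cite[Theorem 2.1]{EH}, which extends \cite{BPS}. In our setting it reads as follows. \emph{Suppose that $V|_\Omega$ is H\"older continuous near a vertex $(d=2)$ or an edge point $(d=3)$ of $\Omega$, and does not vanish at that point. Then every non-zero incident wave has a non-zero scattered far field.} In particular $\ker(S(V)-1)=\{0\}$. By (C), almost surely this applies to $V+\lambda$ for all $\lambda\in\R$.

We also need two facts about plurisubharmonic functions $u_n$ on a domain $\mathcal D\subset\C^k$ that are locally uniformly bounded above. The first is standard \cite[Theorems 3.2.12 and 3.2.13]{H}. Unless $u_n\to-\infty$ locally uniformly, a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic $u$. Along it, $\limsup u_n\le u$ everywhere, with equality almost everywhere. The second fact concerns real points, and we include a proof.

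\begin{lemma}\label{lem:real}
Along such a subsequence, $u_n\to u$ in $k$-dimensional measure on every compact set $J\subset\mathcal D\cap\R^k$ on which $u$ is finite.
\end{lemma}

\begin{proof}
Otherwise, along a further subsequence, $u_n\le u-\eps$ on sets $J_n\subset J$ whose indicator functions converge weak-$*$ to some $\rho\ne0$. Let $x\in J$ be a Lebesgue point of $\rho$ with $\rho(x)>0$. Take a product of small upper half-discs centred at the coordinates of $x$, and let $\omega_z$ be the product of their harmonic measures at $z$. Choose a continuous $v\ge u$ on its closure with $v(x)\le u(x)+\delta$. We have $u_n\le\max(u_n,v)-\eps1_{J_n}$, so the sub-mean inequality in each variable gives
\[
u(z)\le\int v\dd\omega_z-\eps\int\rho\dd\omega_z
\]
for almost every $z$. The right side is continuous, so this holds for every $z$.

Let $z=x+iy(1,\dots,1)$ and $y\downarrow0$. The first integral tends to $v(x)$. The second has lower limit at least $c_k\rho(x)$, since $\omega_z$ has density at least $c_ky^{-k}$ on the cube of side $y$ centred at $x$. A segment is non-thin at its endpoint, so $\limsup u(z)=u(x)$. For small $\delta$ this is a contradiction.
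\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Lemma \ref{lem:cross} and the theorem of Elschner and Hu, there is a Borel set $\X^0\subset\X$ of probability one such that, for $V\in\X^0$, the line $V+\R$ avoids $\Sigma$ and $S-1$ is injective on it.

Let $\mathcal G_k$ be the open set of those $V$ that can be joined to the ball $\{\|\cdot\|_\infty<r_0\}$ by a path in $\mathcal G\cap(V+\X_k)$. By Lemma \ref{lem:connected}, each $V\in\mathcal G$ is joined to $0$ by a path in $\mathcal G$. Approximating this path by polygons shows that $\mathcal G=\bigcup_k\mathcal G_k$. The same lemma then gives $\X^0\subset\bigcup_k(\mathcal G_k+\R)$.

Fix $k$ and condition on $(\omega_j)_{j>k}$. By (B), it suffices to prove the following for each translate $\mathcal V$ of $\X_k$. Every subsequence has a further subsequence along which $u_n\to-\gamma$ locally in Lebesgue measure on
\[
\mathcal V^0:=\mathcal V\cap\X^0\cap(\mathcal G_k+\R).
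\]
We may assume that $\mathcal V^0$ is not empty.

In the complexification of $\mathcal V$, take the union of the balls of Proposition \ref{prop:complex}(i) centred at points of $\mathcal O\cap\mathcal V$. The extensions of $D_n$ agree on overlaps, since they agree at real points. Let $\mathcal D$ be the component containing the real potentials of norm less than $r_0$. On each compact subset of $\mathcal D$, the $u_n$ are defined and uniformly bounded above for large $n$. By Proposition \ref{prop:complex}(ii), they do not tend to $-\infty$. So a subsequence converges in $L^1_{\rm loc}(\mathcal D)$ to a plurisubharmonic function $u$.

Proposition \ref{prop:complex}(i) gives $u\le-\gamma_\sigma$ almost everywhere near any point where $\sigma$ is regular. Since $\gamma_\sigma$ is continuous there, this holds at every such point. In particular $u\le-\gamma$ on $\mathcal D\cap\mathcal V$. As $u$ is upper semicontinuous and $\gamma$ is continuous, the set
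\[
\mathcal Z:=\{V\in\mathcal D\cap\mathcal V:u(V)=-\gamma(V)\}
\]
is closed in $\mathcal D\cap\mathcal V$. By Proposition \ref{prop:complex}(ii), it contains all $V\in\mathcal V$ of norm less than $r_0$.

Let $V\in\mathcal Z\cap\mathcal G$, and take a regular $\sigma$ with $q_\sigma(V)=0$. Near $V$, the plurisubharmonic function $u+\gamma_\sigma$ is non-positive, and it vanishes at $V$. So it vanishes identically near $V$. Since $\gamma=\gamma_\sigma$ at the nearby real points, $V$ is an interior point of $\mathcal Z$. Following the paths in the definition of $\mathcal G_k$, we conclude that $\mathcal G_k\cap\mathcal V\subset\mathcal Z$.

Now let $V\in\mathcal V^0$. The line $V+\R$ lies in $\mathcal O$ and meets $\mathcal G_k$, so it lies in $\mathcal D$. Its intersection with $\mathcal M$ is an interval contained in $\mathcal G$, hence in $\mathcal G_k$, hence in $\mathcal Z$. The endpoints of this interval belong to $\mathcal Z$ by closedness. From any point of $\mathcal Z\cap\mathcal P_+$ on the line, Lemma \ref{lem:hopf} shows that $\mathcal Z$ extends further upwards. From any point of $\mathcal Z\cap\mathcal P_-$, it extends further downwards. Since $\mathcal Z$ is closed, it contains the whole line.

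Thus $u=-\gamma$ on $\mathcal V^0$, and Lemma \ref{lem:real} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:cont}}\label{sec:cont}

Let $R_0(z)$ be the free resolvent. For $r=|x-y|\ge1$ its kernel has the form
\begin{equation}\label{green}
k_z(r)=e^{i\sqrt z\,r}b_z(r),\qquad|\partial_r^jb_z(r)|\le C_jr^{(1-d)/2-j}.
\end{equation}
This is uniform for $|\Re z-E|\le\Im z\le3$, where also $\Re\sqrt z\ge c$ and $\Im\sqrt z\asymp t:=\Im z$.

\begin{proof}[Proof of Proposition \ref{prop:cont}(i)]
Let $\chi$ be a smooth cutoff on the scale $L$, equal to $1$ for $|x|\le L/3$ and to $0$ for $|x|\ge L/2$. Put $J(z):=[-\Delta,\chi]R_0(z)G^*$. Then $R(z)G^*=\chi R_0(z)G^*-R(z)J(z)$. This identity and its adjoint give
\[
T_n(z)-T(z)=-GR_0(z)\chi J(z)+J(\bar z)^*R(z)J(z).
\]
By \eqref{green}, $J(z)$ and $J(\bar z)$ have Hilbert--Schmidt norm at most $Ce^{-ctL}$. Also $\|GR_0(z)\|_2\le Ct^{-1/2}$ and $\|R(z)\|\le1/t$. So the trace norm is at most $Ct^{-1}e^{-ctL}$, which tends to $0$ uniformly for $L^{-1}\log^2L\le t\le1$.
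\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}(ii)]
Let $L$ be large and $\eta=L^{-d}$. We write $T_{L,\alpha}$ for the operator $T_n$ of the box $\Lambda(L,\alpha)$, and $\mathbb E$ for integration over $\alpha\in[1,2]^d$.

\emph{Step 1: condition \textup{(L)}.} We first show that, for $z$ as above with $t\ge\eta/2$,
\begin{equation}\label{variance}
\mathbb E\|T_{L,\alpha}(z)-T(z)\|_1^2\le C\eta/t .
\end{equation}
The trace norm of an operator on $L^2(\Omega)$ is bounded by a constant times the $H^{2d}(\Omega\times\Omega)$ norm of its kernel. By the method of images, the kernel in question is
\[
\sum_{m\in\Z^d\setminus\{0\}}(-1)^{m_1+\dots+m_d}k_z(|x-y^{(m)}|),\qquad y_i^{(m)}=(-1)^{m_i}y_i+m_iL\alpha_i .
\]
Put $\mathbf m:=(m_1^2,\dots,m_d^2)$ and $|m|_\alpha:=(\sum_im_i^2\alpha_i^2)^{1/2}$. The difference $|x-y^{(m)}|-L|m|_\alpha$ is bounded, together with all its derivatives in $(x,y,\alpha)$. By \eqref{green}, the $m$th term is therefore $e^{iL|m|_\alpha\Re\sqrt z}$ times an amplitude whose derivatives in $(x,y,\alpha)$ are all $O((L|m|)^{(1-d)/2}e^{-ctL|m|})$.

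Let $m,m'$ lie in a dyadic shell $b\le|m|<2b$. All $\alpha$-derivatives of $|m|_\alpha-|m'|_\alpha$ are $O(|\mathbf m-\mathbf m'|/b)$, by homogeneity in $\mathbf m$. The gradient has length at least $c|\mathbf m-\mathbf m'|/b$, because $v=\nabla_\alpha|m|_\alpha$ determines $\mathbf m$ through $m_i^2=v_i(\alpha\cdot v)/\alpha_i$.

Majorise the indicator of $[1,2]^d$ by a smooth cutoff supported in $(\frac12,3)^d$, and integrate by parts in $\alpha$. The mean square Sobolev norm of the sum over the shell is then at most
\[
C(Lb)^{1-d}e^{-ctLb}\sum_{m,m'}\prod_{i=1}^d\big(1+L|m_i^2-m_i'^2|/b\big)^{-2}.
\]
Factorising the difference of squares gives
\[
\sum_{0\le j,j'<2b}\big(1+L|j^2-j'^2|/b\big)^{-2}\le2b+2\sum_{h=1}^{2b}\sum_{s\ge1}(1+Lhs/b)^{-2}\le Cb\Big(1+\frac{\log2b}L\Big).
\]
Since $t\ge L^{-d}/2$, the last bracket is at most $C(1+tLb)$. So the mean square norm for the shell is at most $CL^{1-d}b\,e^{-ctLb}$. Summing the square roots over dyadic $b$ proves \eqref{variance}.

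The function $\|T_{L,\alpha}(z)-T(z)\|_1^2$ is subharmonic in $z$. Hence \eqref{variance} remains true with a supremum over $z\in E+i[t,2t]$ inside the expectation, for $\eta\le t\le1$. Summation over dyadic $t$ gives
\[
\mathbb E\sup_{\eta\le t\le1}(t/\eta)^{1/2}\|T_{L,\alpha}(E+it)-T(E+it)\|_1^2\le C .
\]
We discard the set of $\alpha$, of measure at most $\eps/2$, on which the supremum exceeds $2C/\eps$. Condition (L) holds along any sequence of the remaining boxes.

\emph{Step 2: condition \textup{(R)}.} The eigenvalues are $\lambda(m)=\pi^2L^{-2}\,\mathbf m\cdot w$, where now all $m_i\ge1$ and $w:=(\alpha_1^{-2},\dots,\alpha_d^{-2})$. The vector $w$ has a bounded density. Let $K\le L$ be a positive integer and $I_K:=[E-K\eta,E+K\eta]$. Only $|m|\le CL$ can contribute to $I_K$.

We use polar coordinates for $w$. For a given direction, the condition $\lambda(m)\in I_K$ confines $|w|$ to an interval of length $CK\eta$. For $m\ne m'$, the condition $|\lambda(m)-\lambda(m')|\le\delta\eta$ confines the direction to a set of measure $C\delta\eta L^2/|\mathbf m-\mathbf m'|$. Moreover,
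\[
\frac1{|\mathbf m-\mathbf m'|}\le2\prod_{i=1}^2(1+|m_i^2-m_i'^2|)^{-1/2},\qquad\sum_{j,j'\le CL}(1+|j^2-j'^2|)^{-1/2}\le CL,
\]
so $\sum_{m\ne m'}|\mathbf m-\mathbf m'|^{-1}\le CL^{2d-2}$. Therefore $I_K$ contains two eigenvalues within $\delta\eta$ of each other with probability at most $CK\delta$. Likewise, it contains an eigenvalue with $\min_im_i\le\delta L$ with probability at most $CK\delta$. We discard both events for all $K\le L$, with $\delta=c\eps2^{-K}$. For small $c$, the remaining set $\mathcal A_L$ has measure at least $1-\eps$.

Let $\alpha_n\in\mathcal A_{L_n}$. The rescaled eigenfunctions are
\[
\eta^{-1/2}\varphi(x)=\prod_{i=1}^d\sqrt{\frac2{\alpha_i}}\,\sin\Big(\frac{\pi m_ix_i}{L\alpha_i}+\frac{\pi m_i}2\Big).
\]
For $|m|\le CL$ they form a precompact subset of $L^2(\Omega)$, and their norms are bounded below if $\min_im_i\ge\delta L$. Since the norms are bounded above, Lemma \ref{lem:local}(iii) shows that the numbers of eigenvalues in $(E-r,E)$ and in $(E,E+r)$ tend to infinity whenever $\eta\ll r\ll1$. So $s_{j,n}$ is bounded in $n$ for each $j$. Along a diagonal subsequence, all $s_{j,n}$ and $f_{j,n}$ converge. By the definition of $\mathcal A_L$, the $f_j$ are non-zero, and the $s_j$ are distinct and have no finite accumulation point. This is (R).
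\end{proof}

\end{document}
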